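\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Diffusive and superdiffusive fluctuations of a\\ random walk on the voter model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A functional central limit theorem is proved for a random walk with drift whose jump rates are determined by a stationary voter model on $\Z^d$, $d\ge3$. It holds at every density, has a non-degenerate limit, and requires no weak coupling. For $d\ge4$ the walk is diffusive. For $d=3$ its variance is $\Lambda\,t\log t+O(t)$, where $\Lambda$ is an explicit multiple of the squared derivative of the speed with respect to the density. In particular, the walk is superdiffusive on a non-empty open set of densities. The proof squeezes the walk between two walks that are repeatedly restarted, and shows that a restarted walk is almost unable to detect where and when it was restarted. No regeneration times are used.

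The speed is shown to be continuously differentiable in the density, and some questions are left open.
\end{abstract}

\section{Introduction}

\subsection{Background, motivation and outline}

\paragraph{Background.}
Let a random walk on $\Z^d$ jump at rates that are read off from an interacting particle system at its current position. If the particle system forgets its initial configuration quickly and uniformly, then the walk obeys a strong law of large numbers (SLLN) and a functional central limit theorem (FCLT) with diffusive scaling \cite{AHR,RV}. Four classical systems lack this property: the contact process, independent random walks, the exclusion process and the voter model. For the first three, diffusive limits are now known in large parts of the parameter space. See \cite{HS,MV} for the contact process, \cite{HHSST,CP} for independent random walks, and \cite{ASV,HKT} for the exclusion process.

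For the voter model we know of no central limit theorem in the literature. The general results on non-uniformly mixing environments \cite{ABBT,ABHS,BHT} need a faster decay of correlations than the voter model has in low dimension. The SLLN for attractive systems in \cite{BH} starts from a constant configuration, which for the voter model is absorbing. Blondel, Hil\'ario and Teixeira \cite{BHT} ask for fluctuation results under weak mixing. Whether slow mixing can make the fluctuations anomalous is asked by Avena and Thomann \cite{AT} and by Baldasso, Hil\'ario, Kious and Teixeira \cite{BHKT}, mainly with trapping in mind.

\paragraph{Motivation.}
A fast walk on the exclusion process leaves behind the particles it has met, and this produces regeneration times. On the voter model speed does not help in this way, because the equilibrium itself has spatial correlations of order $|x|^{2-d}$. For $d=3$ these are not even summable along a line. We determine the fluctuations of a ballistic walk in all dimensions $d\ge3$, and find that anomalous scaling does occur for $d=3$, without any trapping.

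Superdiffusion caused by non-summable correlations along the mean trajectory is known for tracers in random flows in a weak-coupling limit \cite{FK,KR}. A logarithmically superdiffusive invariance principle is known for incompressible drifts \cite{ABK}. In our model the coupling is of order one, and no invariant measure is available for the environment seen from the walk.

The proof has three parts. First, since trajectories do not cross, restarting the walk from a more or less favourable position gives upper and lower bounds. Monotone restarting was used by den Hollander and dos Santos \cite{HS}, and non-crossing is central in \cite{BHT,HKT}. Second, we show that the place and time of a restart hardly matter. Hitting times can therefore be replaced by partial sums of a stationary sequence, with an error much smaller than their fluctuations. Third, we iterate this replacement to find the linear response of the walk to the remote past of the environment, which gives the covariances of the stationary sequence.

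\paragraph{Outline.}
The model and the theorems are in Sections~\ref{s:model}--\ref{s:thms}, and Section~\ref{s:disc} discusses their scope. Sections~\ref{s:constr} and \ref{s:voter} provide the tools. Section~\ref{s:lln} contains the restart argument and the SLLN, Section~\ref{s:speed} treats the speed, and Section~\ref{s:clt} proves the main theorem.

\subsection{Model}\label{s:model}

Let $d\ge3$. In the voter model $\xi=(\xi_t)_{t\in\R}$ on $\{0,1\}^{\Z^d}$, each site copies the opinion of a uniformly chosen neighbour at rate $1$. We take $\xi$ in its extremal equilibrium with density $\rho\in(0,1)$; see \cite[Chapter V]{Li}.

Given $\xi$, the walk $W$ starts from $W_0=0$. When $W_t=x$ and $\xi_t(x)=i$, it jumps to
\[
x+e_1 \text{ at rate } \alpha_i,\qquad x-e_1 \text{ at rate } \beta_i,\qquad
x\pm e_j \text{ at rate } \kappa \quad (2\le j\le d),
\]
where $\kappa\ge0$. With $v_i:=\alpha_i-\beta_i$, we assume that
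\begin{equation}\label{rates}
\alpha_1\ge\alpha_0,\qquad \beta_0\ge\beta_1\ge0,\qquad 0<v_0<v_1 .
\end{equation}
Thus both opinions push the walk to the right, and opinion $1$ pushes harder. The first two conditions follow from the third if the total jump rate does not depend on $i$. We write $W=(X,Y)$ with $X\in\Z$ and $Y\in\Z^{d-1}$. The component $Y$ is a simple random walk independent of $\xi$, so only $X$ is of interest. The joint law of $\xi$ and $W$ is denoted by $\P$.

\subsection{Theorems}\label{s:thms}

The first theorem collects what we need to know about the speed.

\begin{theorem}\label{t:speed}
Assume \eqref{rates}.\\
(a) For every $\rho\in(0,1)$ there is a $v(\rho)\in[v_0,v_1]$ such that, for every $\eps>0$, the probability $\P(|X_t-v(\rho)t|>t^{1/2+\eps})$ decays faster than any power of $t$. Moreover, $X_t/t\to v(\rho)$ a.s.\\
(b) The function $v$ is non-decreasing and continuously differentiable on $(0,1)$, with $v(0+)=v_0$ and $v(1-)=v_1$.
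\end{theorem}

Let $G$ be the Green function of simple random walk on $\Z^d$. The main result is the following.

\begin{theorem}\label{t:main}
Assume \eqref{rates}, and let $\rho\in(0,1)$.\\
(a) There are $D(\rho)\in\R$ and $c>0$ such that, as $t\to\infty$,
\begin{equation}\label{varX}
\Var X_t=\Lambda(\rho)\,t\log t+D(\rho)\,t+O(t^{1-c}),
\end{equation}
where $\Lambda(\rho)=0$ for $d\ge4$, and
\[
\Lambda(\rho)=\frac{3\rho(1-\rho)}{\pi G(0)}\,\frac{v'(\rho)^2}{v(\rho)}\qquad\text{for } d=3 .
\]
If $\Lambda(\rho)=0$, then $D(\rho)>0$.\\
(b) Under $\P$, the process
\[
\left(\frac{X_{nt}-v(\rho)nt}{\sqrt{\Var X_n}}\right)_{t\ge0}
\]
converges weakly in Skorokhod space to standard Brownian motion as $n\to\infty$.\\
(c) For $d=3$, the set $U:=\{\rho\colon\Lambda(\rho)>0\}$ is open and non-empty, and $v(U)$ has full Lebesgue measure in $[v_0,v_1]$.
\end{theorem}

The formula for $\Lambda$ can be understood as follows. In a large region where the density is $\rho+\varphi$, the walk gains speed $v'(\rho)\varphi$. Two points that it visits a time $u$ apart are at distance about $vu$, so the values of $\varphi$ there have covariance about $3\rho(1-\rho)/(2\pi G(0)vu)$. Integrating over pairs of times gives $\Lambda\,t\log t$.

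\subsection{Discussion}\label{s:disc}

\noindent{\bf 1.} We expect that $v'(\rho)>0$ for all $\rho$, so that $U=(0,1)$. This is not proved here. If $v'$ has a zero, then Theorem~\ref{t:main} gives a non-degenerate diffusive limit at that density.

\medskip\noindent{\bf 2.} The assumption $v_0>0$ makes the walk ballistic in every environment. We do not treat $v_0\le0<v_1$. There the case of zero speed should behave differently in low dimension.

\medskip\noindent{\bf 3.} The choice $\kappa=0$ is allowed. For $d=3$ it gives a superdiffusive nearest-neighbour walk on $\Z$ in a stationary, positively associated dynamic environment, namely, the trace of the voter model on a line.

\section{Construction}\label{s:constr}

Throughout, $n$ is a large parameter, $c,C>0$ are constants that may change from line to line, $|\cdot|$ is the supremum norm, and $\bar Z:=Z-\E Z$. A quantity is \emph{negligible} if it is $O(n^{-M})$ for every $M$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. As in \cite{EKY}, we write
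\[
Z\prec b\quad\text{or}\quad Z=O_\prec(b)
\]
if $|Z|\le n^\eps b$ w.o.p.\ for every $\eps>0$. We also use this for deterministic $Z$. All moments of the variables that we meet are bounded by powers of $n$. Hence, for $b\ge n^{-C}$, the bound $Z\prec b$ is equivalent to $\|Z\|_p\prec b$ for all $p$. Estimates are uniform in the free parameters, and in $\rho\in I$ for a fixed compact interval $I\subset(0,1)$. So we may take union bounds over polynomially many events.

\subsection{Voter model}\label{s:vm}

For each ordered pair of neighbours $(x,y)$, take a Poisson process on $\R$ of rate $1/2d$. Its points are \emph{arrows at $x$}, and tell $x$ to copy $y$. Following the arrows backwards in time from $(x,t)$ gives the \emph{lineage} of $(x,t)$. Lineages are coalescing rate-$1$ simple random walks. Points whose lineages coalesce form a \emph{tree}. Give the trees independent Bernoulli$(\rho)$ \emph{labels}, and let $\xi_t(x)$ be the label of the tree of $(x,t)$. This is the stationary voter model. We write $p_u$ and $P_u$ for the kernel and the semigroup of the rate-$1$ walk.

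We use four standard facts.
\begin{enumerate}
\item[(V1)] $\Cov(\xi_0(0),\xi_0(x))=\rho(1-\rho)G(x)/G(0)$ \cite[Section V.1]{Li}. For $d=3$ we have $G(re_1)=3/(2\pi r)+O(r^{-3})$ \cite[Theorem 4.3.1]{LL}.
\item[(V2)] A given site is occupied at time $-t$ by some lineage from $\Z^d\times\{0\}$ with probability at most $C/t$ \cite{BG}.
\item[(V3)] The space-time field $\xi$ is associated, i.e., increasing functions of it are non-negatively correlated. This follows from Harris' theorem \cite[Section II.2]{Li}, by starting from a product measure in the remote past.
\item[(V4)] Suppose that values of $\xi$ are queried one by one at increasing times, each query depending on the previous answers. Then the lineages may be generated from walks with independent increments, one for each query. A new lineage follows its own walk until it meets an earlier lineage, and follows that lineage afterwards.
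\end{enumerate}

\begin{lemma}\label{l:reg}
For $1\le u\le n^C$, $0\le t\le u$ and $y\in\Z^d$,
\[
P_u\xi_0(0)-\rho\prec u^{-1/4},\qquad P_u\xi_t(y)-P_u\xi_0(0)\prec(1+|y|+\sqrt t\,)\,u^{-3/4}.
\]
\end{lemma}

\begin{proof}
Let $\Delta$ be the generator of $P_u$. Then $d\xi_r(x)=\Delta\xi_r(x)\,dr+dM_r(x)$, where the martingales $M(x)$ have unit jumps, have no common jumps, and satisfy $d\langle M(x)\rangle_r\le dr$. Therefore
\[
P_u\xi_t(y)-\rho=\int_{-\infty}^t\sum_x p_{u+t-r}(y-x)\,dM_r(x),
\]
the term at $-\infty$ vanishing in $L^2$ by (V1). For $w\ge u$, Plancherel's formula gives
\[
\|p_w\|_{\ell^2}^2\le Cw^{-3/2},\qquad \|p_{w+t}(\cdot-y)-p_w\|_{\ell^2}^2\le C(|y|^2+t)\,w^{-5/2}.
\]
So the two quantities in the lemma are terminal values of martingales with predictable quadratic variation at most $Cu^{-1/2}$ and $C(|y|^2+t)u^{-3/2}$, respectively. Their jumps are at most $Cu^{-3/2}$. Bernstein's inequality for martingales completes the proof.
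\end{proof}

\subsection{Random walk on top of voter model}\label{s:rw}

A \emph{noise} is a family of independent Poisson clocks on $\R$, independent of $\xi$. Clocks of rates $\alpha_0$, $\beta_1$ and $\kappa$ trigger the jumps $e_1$, $-e_1$ and $\pm e_j$. A clock of rate $\alpha_1-\alpha_0$ triggers the jump $e_1$ if the walk sits on a $1$. A clock of rate $\beta_0-\beta_1$ triggers the jump $-e_1$ if it sits on a $0$. One noise drives walks from all space-time points simultaneously. This is a variant of the monotone construction in \cite{HS}.

Consider two walks with the same noise and the same $Y$-component, in environments $\xi\le\xi'$. A ring changes $X'-X$ by at most $1$, and cannot make it negative when it is zero. Hence
\begin{equation}\label{mono}
X_t\le X'_t\quad\Longrightarrow\quad X_{t'}\le X'_{t'}\ \text{ for all } t'\ge t .
\end{equation}
The increments of $X$ lie between those of the walks in the two constant environments. So w.o.p., simultaneously for all environments, all starting points and all $0\le t\le t'\le n^C$,
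\begin{equation}\label{apriori}
\tfrac12v_0(t'-t)-\log^2n\le X_{t'}-X_t\le2v_1(t'-t)+\log^2n .
\end{equation}

Let $T^z_m$ be the time that the walk from the space-time point $z$ needs to increase its first coordinate by $m$. Put $T_m:=T_m^{(0,0)}$ and $V(m):=\Var T_m$. Define boxes and tubes by
\begin{align*}
B_\ell&:=\{(x,t)\colon |x|\le\ell,\ 0\le t\le\ell^2\},\\
\mathcal T_\ell&:=\{(x,t)\colon |x_1|\le\ell,\ |x_j|\le\sqrt\ell\ \text{ for } j\ge2,\ 0\le t\le\ell\}\subset B_\ell .
\end{align*}
Let $n^c\le m\le n^C$ and $\ell=m\log^2n$. Whatever the environment, up to time $T_m$ the walk w.o.p.\ stays in $\mathcal T_\ell$ and makes at most $\ell$ queries. At negligible cost we may thus treat $T_m$ as a function, bounded by $\ell$, of the noise and of $\xi$ in $\mathcal T_\ell$. We do so without further comment.

Call $a\in[0,1]$ \emph{admissible} if $\bar T_n\prec n^a$. By \eqref{apriori}, $a=1$ is admissible. By the definition of $\prec$, there is a smallest admissible exponent.

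\begin{lemma}\label{l:unif}
Let $a$ be admissible and $\eps>0$. Then w.o.p.\ $|T_k^z-\E T_k|\le n^\eps k^a$ for all $1\le k\le n^C$ and all $|z|\le n^C$.
\end{lemma}

\begin{proof}
For $k\le n^{\eps/2}$ use \eqref{apriori}. For larger $k$, take a union bound over starting times in $n^{-M}\Z$. Two walks started from the same site between the same consecutive rings coincide, and the gaps between rings are $O_\prec(1)$. Every relevant gap meets $n^{-M}\Z$, except with probability $O(n^{C-M})$, and $M$ is arbitrary.
\end{proof}

\section{More on the voter model}\label{s:voter}

This section contains three estimates. The first bounds correlations between distant regions. The second and third say that a limited number of queries cannot detect a small change of the initial configuration or of the clock.

\paragraph{Correlations.}
For $A\subset B_\ell$, let $N(A)$ be the expected number of sites occupied at time $-\ell^2$ by lineages from $A$. Lineages move a distance $O_\prec(\sqrt t\,)$ in time $t\ge1$. Applying (V2) with $t=\ell^2$ and with $t=\ell$, we get
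\begin{equation}\label{mass}
N(B_\ell)\prec\ell^{d-2},\qquad N(\mathcal T_\ell)\prec\ell^{(d-1)/2}.
\end{equation}

\begin{lemma}\label{l:corr}
Let $A\subset B_\ell$ with $n^c\le\ell\le n^C$, and let $f,f'$ be bounded by $n^C$. The following bounds hold uniformly in $\rho\in(0,1)$, up to negligible additive terms.\\
(a) Let $r$ be an integer with $n^c\ell\le r\le n^C$, and let $J,J'\subset\{0,\dots,n\}$ be disjoint. If $f$ and $f'$ are functions of $\xi$ in $\bigcup_{j\in J}(A+jre_1)$ and in $\bigcup_{j\in J'}(A+jre_1)$, respectively, then
\[
\Cov(f,f')\prec N(A)\,r^{2-d}\,\|f\|_2\|f'\|_2 .
\]
(b) If $f$ is a function of $\xi$ in $A$ and $2\ell^2\le S\le n^C$, then
\[
\Var\E[f\mid\xi_{-S}]\prec N(A)\,S^{1-d/2}\,\|f\|_2^2 .
\]
\end{lemma}

\begin{proof}
(a) By martingale convergence we may assume that $f,f'$ depend on finitely many points; the bounds below do not depend on these points. Let $F,F'$ be the two forests formed by their lineages.

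Reveal the forests backwards in time. For $z=(x,t)\in F$, consider the change in the conditional expectation of $f$ when the lineage at $z$ jumps. Let $\psi(z)^2$ be its square, averaged over the $2d$ directions. Next, given $F$, expand $f=\sum_Q\hat f(Q)\chi_Q$ in the orthonormal Walsh basis of the labels, where $Q$ runs over sets of trees. For a tree $z$ put $\psi(z)^2:=\sum_{Q\ni z}\hat f(Q)^2/|Q|$. Then $\psi\ge0$ is determined by $F$, and we set $\psi=0$ off $F$. Define $\psi'$ from $f'$ in the same way.

Write $\int$ for the sum over $x$ and integral over $t$, plus the sum over trees. The covariation formula for the two Doob martingales, Parseval's identity and the Cauchy--Schwarz inequality give
\begin{equation}\label{psi}
\E\!\int\psi^2=\Var f,\qquad \E\!\int\psi'^2=\Var f',\qquad |\Cov(f,f')|\le\E\!\int\psi\psi' .
\end{equation}

Let $S:=r^2n^{-\eps}$ with $\eps$ small. Call a forest \emph{regular} if, for each $u\in\{S,S+1,\dots\}$, each of its lineages jumps at most $n^\eps\log u$ times during $[-u-1,-u]$. Let $E$ be the event that $F,F'$ are regular and do not meet at times later than $-S$. This event holds w.o.p. By the Burkholder--Davis--Gundy inequality, $\int\psi\psi'$ has a polynomially bounded second moment, so the contribution of $E^c$ to \eqref{psi} is negligible.

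On $E$, only trees and points earlier than $-S$ contribute. For such $z$, let $k(z)$ be the number of sites of $F$ at time $-S$ whose lineage passes through $z$ (or belongs to $z$, if $z$ is a tree). Define $k'(z)$ from $F'$ likewise. Both are at least $1$ where $\psi\psi'\ne0$. We claim that, for $z$ in $F$,
\begin{equation}\label{schur}
\E[1_E\,k'(z)\mid F]\le\lambda\,k(z),\qquad \lambda:=n^{C\eps}N(A)\,r^{2-d}.
\end{equation}
Given $F$, generate $F'$ by following independent arrows until $F$ is hit. A lineage counted by $k'(z)$ must hit one of the $k(z)$ lineages of $F$ that lead from time $-S$ to $z$. Fix one of the latter. We bound the number of lineages that hit it by counting them at time $-\ell^2$ and letting each continue as a free walk. A free walk visits a site during a unit time interval with at most $e$ times the probability of being there at the end of the interval. Also,
\[
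\sup_x\sum_{j=0}^np_u(x-jre_1)\le Cu^{-d/2}\min\{1+\sqrt u/r,\ n\}.
\]
By regularity, the expected number of lineages that hit the fixed one is therefore at most
\[
CN(A)\sum_{u\in\{S,S+1,\dots\}}n^\eps(\log u)\,u^{-d/2}\min\{1+\sqrt u/r,\ n\}\le\lambda .
\]
This proves \eqref{schur}, and the same holds with $F,F'$ exchanged. As in the Schur test,
\[
\E\Big[1_E\!\int\psi\psi'\Big]\le\E\Big[1_E\!\int\psi^2\frac{k'}k\Big]^{1/2}\,\E\Big[1_E\!\int\psi'^2\frac k{k'}\Big]^{1/2}\le\lambda\|f\|_2\|f'\|_2 ,
\]
where the integrals run over the common part of the forests. Since $\eps$ is arbitrary, (a) follows.

(b) Let $f'$ be $f$ recomputed after resampling all arrows later than $-S$. Then $\Var\E[f\mid\xi_{-S}]=\Cov(f,f')$, and times later than $-S$ do not contribute to the covariation. Repeat the argument with this $S$, with $E$ the event that both forests are regular, and with only the term $j=0$.
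\end{proof}

The passage from correlations to moments uses random signs, as in Bryc and Smole\'nski \cite{BS}.

\begin{corollary}\label{c:ros}
Let $K\le n$ and $n^c\le\ell\prec L\le n^C$. For $0\le k<K$, let $Z_k$ be a function of $\xi$ in $B_\ell+kLe_1$ and of its own independent noise. If $|Z_k|\le b$ with $1\le b\le n^C$, and $\Var Z_k\le V$, then, uniformly in $\rho\in(0,1)$,
\[
\sum_{k<K}\bar Z_k\prec\sqrt{KV}+b .
\]
\end{corollary}

\begin{proof}
It suffices to sum over one residue class modulo $\lceil n^\eps\rceil$, for arbitrarily small $\eps$. Split the class into two sets $J,J'$. Let $f,f'$ be polynomially bounded functions of $(Z_k)_{k\in J}$ and of $(Z_k)_{k\in J'}$. After averaging over the noises, Lemma~\ref{l:corr}(a) and \eqref{mass} give $|\Cov(f,f')|\le\lambda\|f\|_2\|f'\|_2$ up to a negligible term, with $\lambda:=n^{-\eps/2}$.

Fix $p\ge2$ with conjugate exponent $p'$. Cut $f$ and $f'$ into $O(\log n)$ pieces according to the dyadic size of their modulus, leaving remainders below $n^{-M}$ with $M$ arbitrary. Two pieces of sizes $2^i,2^j$, supported on events of probabilities $q,q'$, have covariance at most
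\[
C2^{i+j}\min\{\lambda\sqrt{qq'},\,q\}\le C\lambda^{2/p}\,2^iq^{1/p'}\,2^jq'^{1/p}
\]
in modulus. Hence $|\Cov(f,f')|\le\frac14\|f\|_{p'}\|f'\|_p$, again up to negligible terms.

Let $H,H'$ be the sums of $\bar Z_k$ over $J,J'$. Taking $f=|H|^{p-1}\operatorname{sgn}H$ and $f'=H'$, we find $\|H\|_p\le\|H-H'\|_p+\frac14\|H'\|_p+1$. Together with the symmetric inequality this gives $\|H+H'\|_p\le3\|H-H'\|_p+3$. Now choose $J$ uniformly at random and apply Khintchine's inequality:
\[
\Big\|\sum\bar Z_k\Big\|_p\le C_p\Big\|\sum\bar Z_k^2\Big\|_{p/2}^{1/2}+3 .
\]
We deduce $\|\sum\bar Z_k\|_p\le C_p(\sqrt{KV}+b)$ by induction along $p=2,4,8,\dots$. The case $p=2$ is immediate. For the step, $\bar Z_k^2$ is bounded by $4b^2$ and has variance at most $4b^2V$, so $\|\sum\bar Z_k^2\|_{p/2}\le KV+C(b\sqrt{KV}+b^2)$.
\end{proof}

\paragraph{Changing the initial configuration.}
From now on,
\[
\delta:=10^{-3},\qquad s:=n^{2-3\delta},\qquad u_1:=n^{0.9},\quad u_2:=n^{1.2},\quad u_3:=n^{1.36}.
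\]
Call two configurations $\eta,\eta'$ \emph{close} if, for all $|x|\le n^2$,
\begin{equation}\label{close}
\begin{aligned}
|P_{u_i}\eta(x)-\rho|+|P_{u_i}\eta'(x)-\rho|&\le n^\delta u_i^{-1/4}, && i=1,2,3,\\
|P_{u_i}(\eta-\eta')(x)|&\le n^{1/2+\delta}u_i^{-3/4}, && i=2,3.
\end{aligned}
\end{equation}

\begin{lemma}\label{l:insens}
Let $\eta,\eta'$ be close, $m\le n$, and $n$ large. The laws of $T_m$ in the voter models started at time $-s$ from $\eta$ and from $\eta'$ are within $n^{-1/60}$ in total variation.
\end{lemma}

\begin{proof}
Generate the lineages as in (V4), running each of the independent walks down to time $-s$. We discard the negligible event that there are more than $n^{1+\delta}$ queries, or that one of these walks leaves $\{|x|\le n^2\}$.

A \emph{rule} is a $[0,1]$-valued function $q$ of the trajectory of a walk. Under rule $q$, each walk receives a Bernoulli$(q)$ label. The label answers the query if the lineage meets no earlier lineage; otherwise the earlier answer is repeated. Let $w(u)$ be the position of a walk at time $-s+u$, and put
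\[
q_0:=\eta(w(0)),\qquad q_i:=P_{u_i}\eta(w(u_i)),\quad i=1,2,3 .
\]
Define $q_i'$ from $\eta'$ likewise. We have to compare the rules $q_0$ and $q_0'$.

\emph{Claim.} Let $1\le u\le s/2$. Suppose that $|q-\tilde q|\le\Delta$, and that $q,\tilde q$ have the same conditional mean given the walk down to time $-s+u$. Then the laws of $T_m$ under the two rules differ in total variation by at most
\begin{equation}\label{cost}
Cn^{2+2\delta}s^{-3/2}\,u\Delta=Cn^{-1+6.5\delta}\,u\Delta .
\end{equation}

To prove this, change the rule for one walk at a time, say for walk $i$. Condition on all randomness except its label $b$ and its final part $w$, which covers the times $[-s,-s+u]$. The indicator of an event for $T_m$ is then a function $\Phi(w,b)$. The change of rule alters its conditional mean by
\[
\E\big[(q-\tilde q)(w)\,\{\Phi(w,1)-\Phi(w,0)\}\big].
\]
Let $\Phi^*(b)$ be the outcome of the run in which walk $i$ has label $b$ and its final part is deleted, so that this part meets nothing. This run does not depend on $w$, and $q-\tilde q$ has mean zero. We may therefore replace $\Phi(w,b)$ by $\Phi(w,b)-\Phi^*(b)$. The difference vanishes unless $w$ meets another walk $j$ of that run.

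Of the walks $i$ and $j$, the one with the larger index is, given the other one and its own starting point, a free walk started at a non-negative time. During $[-s,-s+u]$ it occupies any given site with probability at most $Cs^{-3/2}$. Counting the jumps of either walk that bring the two together, we see that they meet in this period with probability at most $Cus^{-3/2}$. Summation over $i,j$ proves the claim.

We now pass through the rules
\[
q_0\ \to\ q_1\ \to\ q_2\ \to\ q_2'+q_3-q_3'\ \to\ q_2'\ \to\ q_1'\ \to\ q_0' .
\]
By \eqref{close}, all but the first and the last take values in a compact subinterval of $(0,1)$. The claim applies to the first three steps with $u=u_1,u_2,u_3$ and $\Delta=1$, $2n^{\delta-0.225}$, $2n^{\delta-0.4}$, respectively. It applies to the last two steps as to the first two. Each time, \eqref{cost} is at most $Cn^{-0.0175}$.

In the remaining step, each label probability changes by $|q_3-q_3'|\le n^{\delta-0.52}$. By the chain rule, the relative entropy is at most $Cn^{1+\delta}n^{2\delta-1.04}=Cn^{-0.037}$. Pinsker's inequality finishes the proof.
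\end{proof}

\paragraph{Changing the clock.}
The next lemma is needed only for the non-degeneracy of the limit.

\begin{lemma}\label{l:clock}
Let $A\subset\Z^d\times[0,Cn]$ have at most $n^\delta$ points in each unit time interval, and let $\zeta:=n^{-19/20}$. Start two voter models, with rates $1$ and $1+\zeta$, from the same configuration at time $0$. Then the total variation distance between their laws on $A$ tends to $0$, uniformly in $A$ and in the configuration.
\end{lemma}

\begin{proof}
We first show that the relative entropy of $p_t$ with respect to $p_{(1+\zeta)t}$ is at most $C\zeta^2$ for $t\ge d$. Since the coordinates are independent, it suffices to consider the one-dimensional kernel $e^{-t}I_{|k|}(t)$ for $t\ge1$. For $k\ge0$ we have $tI_k'/I_k=k+tI_{k+1}/I_k$, and by \cite{Am},
\[
\sqrt{t^2+(k+1)^2}-(k+1)\le tI_{k+1}(t)/I_k(t)\le\sqrt{t^2+k^2}-k .
\]
Hence $-1\le t\,\partial_t\log(e^{-t}I_k(t))\le k^2/2t$. The log-likelihood ratio is thus at most $\zeta(1+k^2/t)$ in modulus. The relative entropy is bounded by the sum of the second moments of this ratio under the two laws, which is at most $C\zeta^2$.

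Run independent walks backwards from the points of $A$, as in (V4), and cut time into slabs of length $H:=n^{1/8}$. Call a walk \emph{crowded} in a slab if it starts in that slab, or if it enters the slab within distance $4H$ of another walk or of a starting point in the slab. In each slab, record the full trajectories of the crowded walks and only the increments of the others. W.o.p.\ no walk jumps more than $2H$ times in a slab. In that case the record determines all meetings and endpoints, and hence the opinions on $A$.

A walk of age $u$ lies in a given ball of radius $4H$ with probability at most $CH^3(1+u)^{-3/2}$. There are at most $Cn^{2\delta}(1+u)$ pairs of walks whose larger age is in $[u,u+1)$. So the expected number of crowded walks in a slab is at most $Cn^{2\delta}(H^3\sqrt n+H^4)$. A crowded walk contributes at most $H\zeta^2$ to the relative entropy of the record, and any other walk at most $C\zeta^2$. The total is at most
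\[
C\zeta^2\,\frac nH\,\big(n^{1+\delta}+n^{2\delta}H^4\sqrt n\big)\le C\zeta^2n^{15/8+2\delta}\longrightarrow0 .\qedhere
\]
\end{proof}

\section{The strong law of large numbers}\label{s:lln}

In Section~\ref{s:blocks} we compare hitting times with sums of a stationary sequence. In Section~\ref{s:conc} we use the comparison to lower the admissible exponent to $\frac12$, and we prove Theorem~\ref{t:speed}(a).

\subsection{Restarting the walk: block decomposition}\label{s:blocks}

Let $a>0$ be admissible and $0<\theta\le a\delta/4$. Put
\begin{equation}\label{scales}
K:=\lfloor n^\theta\rfloor,\qquad L:=\lfloor n/K\rfloor,\qquad R:=\lfloor n^{1-\delta}\rfloor,\qquad m:=L-R .
\end{equation}
As in Bernstein's method, we divide the first coordinate into \emph{blocks} $[kL,kL+m]$, separated by \emph{gaps} of length $R$. Let $\tau_k$ be the time that a walk from $(kLe_1,0)$ needs to advance by $m$. These walks all start at time $0$ and use the same $\xi$, but they have independent noises. The sequence $(\tau_k)$ is stationary. It is also associated, by (V3) and \eqref{mono}: given $\xi$, the $\tau_k$ are independent, with laws that decrease stochastically in $\xi$. Put $\Sigma_j:=\sum_{k<j}\tau_k$.

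\begin{proposition}\label{p:blocks}
(a) $\bar T_n\prec\sqrt{KV(m)}+m^a$.\\
(b) For large $n$ there is a coupling of $(\xi_{-s},(T_{jL})_j)$ and $(\xi_{-s},(\Sigma_j)_j)$ in which the first components are equal and
\begin{equation}\label{approx}
\Big\|\max_{j\le2K}|T_{jL}-\Sigma_j-j\,\E T_R|\Big\|_2\le n^{a-a\delta/5}.
\end{equation}
\end{proposition}

By \eqref{apriori}, $T_n-T_{KL}\prec K$ and $T_{2n}-T_{2KL}\prec K$. These differences are smaller than all the errors above.

\begin{proof}
\emph{Step 1: two restarted walks.} Fix a small $\eps>0$, and put
\[
h:=n^\eps R^a,\qquad w^+:=\E T_R+h,\qquad w^-:=(\E T_R-h)\vee0 .
\]
Let $t_0^\pm:=0$. At time $t_k^\pm$ start a walk from the site $(kL,Y_{t_k^\pm})$, using the noise of $W$. Let $\tau_k^\pm$ be the time that it needs to advance by $m$, and set
\[
t_{k+1}^\pm:=\lceil t_k^\pm+\tau_k^\pm+w^\pm\rceil .
\]
We claim that w.o.p.
\begin{equation}\label{sandwich}
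t_k^-\le T_{kL}\le t_k^+\quad\text{and}\quad X_{t_k^+}\ge kL\qquad\text{for all } k\le2K .
\end{equation}
Argue by induction. By Lemma~\ref{l:unif} and \eqref{apriori}, w.o.p.\ every crossing of a gap takes a time that is larger than $1$ and within $h/2$ of $\E T_R$. The walk started at $t_k^-$ stays ahead of $X$, by \eqref{mono}, and does not reach $(k+1)L$ before $t_{k+1}^-$. The walk started at $t_k^+$ stays behind $X$ and reaches $(k+1)L$ by time $t_{k+1}^+-h/2$. By \eqref{apriori}, it is still beyond that level at time $t_{k+1}^+$. This proves \eqref{sandwich}.

\emph{Step 2: forgetting the starting points.} Let $\xi^k$ be the voter model started from $\xi_{-s}$ at time $-s$ that uses the original arrows at sites with $kL-R/2\le x_1<kL+m+R/2$, and fresh arrows elsewhere. Given $\xi_{-s}$, the $\xi^k$ are independent. The walks crossing block $k$ make their queries at times $O_\prec(n)$ and at sites with $kL-\log^2n\le x_1\le kL+m$. Since $\sqrt s\le 2n^{-\delta/2}R$, w.o.p.\ the lineages of all such points within distance $n^2$ stay in the $k$-th slab down to time $-s$. This holds uniformly in $\xi_{-s}$. At negligible cost we may therefore compute $\tau_k^\pm$ and $\tau_k$ in $\xi^k$.

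Fix a sign. Condition on $\xi_{-s}$, on $\xi^0,\dots,\xi^{k-1}$, and on the noise up to the stopping time $t=t_k^\pm$. Put $y:=(0,Y_t)$ and
\[
\eta:=\xi_{-s}(kLe_1+\cdot),\qquad \eta':=\xi^k_{t-s}(kLe_1+y+\cdot).
\]
The conditional law of $\tau_k^\pm$ is that of $T_m$ in a voter model started at time $-s$ from the random configuration $\eta'$. The law of $\tau_k$ given $\xi_{-s}$ is the same with $\eta$ in place of $\eta'$.

W.o.p.\ $t$ is an integer in $[0,n^{1+\delta/2}]$ and $|y|\le n^{(1+\delta)/2}$. For each deterministic pair $(t,y)$ in this range, $\eta$ and $\eta'$ are close w.o.p., by Lemma~\ref{l:reg}. By Markov's inequality, w.o.p.\ $\xi_{-s}$ is such that they are close with conditional probability at least $1-1/n$, for all $k,t,y$ at once. By Lemma~\ref{l:insens}, the two conditional laws are then within $n^{-1/100}$ in total variation.

Couple them maximally, for $k=0,\dots,2K-1$ in turn. This gives, for each sign, a copy $(\Sigma_j^\pm)$ of $(\Sigma_j)$ with the correct joint law with $\xi_{-s}$. Off a negligible event, the number of mismatches is dominated by a Binomial$(2K,n^{-1/100})$ variable. So it is $O_\prec(1)$, and it is non-zero only on an event $E$ with $\P(E)\le CKn^{-1/100}$. By Lemma~\ref{l:unif}, a mismatch costs $O_\prec(m^a)$. Hence
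\begin{equation}\label{tpm}
|t_j^\pm-\Sigma_j^\pm-j\,\E T_R|\le CKh+O_\prec(m^a)\,1_E,\qquad j\le2K .
\end{equation}

\emph{Step 3: conclusion.} For small $\eps$ we have $Kh\le m^a$. Corollary~\ref{c:ros}, applied to $\bar\tau_k$ truncated at $n^\eps m^a$ with $\eps$ arbitrary, gives $\bar\Sigma_K\prec\sqrt{KV(m)}+m^a$. By \eqref{sandwich} and \eqref{tpm}, $T_{KL}$ is within this distance of a constant, and hence of its mean. This proves (a).

For (b), let $Z:=\max_{j\le 2K}|T_{jL}-\Sigma_j^+-j\,\E T_R|$. The right-hand side of \eqref{tpm} has mean $O(Kh)$, and $\E\Sigma_j^+=\E\Sigma_j^-$. So $\E(t_j^+-t_j^-)\le CKh$, and \eqref{sandwich} gives $\E Z\le CK^2h$.

Next, \eqref{sandwich}, \eqref{tpm} and admissibility bound $\Sigma_j^+$ from below and $\Sigma_j^-$ from above by $\E T_{jL}-j\,\E T_R+O_\prec(n^a)$. Since $\Sigma_j^\pm$ have the same law, both bounds hold for $\Sigma_j^+$. Thus $Z\prec n^a$, and
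\[
\E Z^2\prec n^aK^2h\le n^{2a-a\delta/2+\eps}.
\]
Take $\eps$ small to get \eqref{approx}.
\end{proof}

\subsection{Concentration}\label{s:conc}

\begin{proposition}\label{p:conc}
The exponent $\frac12$ is admissible. Moreover, there is a $\mu=\mu(\rho)\in[1/v_1,1/v_0]$ such that $\mu_n:=\E T_n/n$ satisfies $\mu_n-\mu=O(n^{-1/2-c})$.
\end{proposition}

\begin{proof}
Suppose that the smallest admissible $a$ exceeds $\frac12$. Since $V(m)\prec m^{2a}$, Proposition~\ref{p:blocks}(a) shows that $a-\theta(a-\frac12)$ is admissible, which is a contradiction.

Now take $a=\frac12$ and $\theta=\delta/8$. By \eqref{approx}, $\E T_{jL}=j(\E T_m+\E T_R)+O(n^{1/2-c})$ for $j\le2K$. For $n\le n'\le2n$ we have $T_{n'}-T_{jL}\prec L$ with $j=\lfloor n'/L\rfloor$. Hence $\mu_{n'}-\mu_n=O(n^{-c})$, and so $\mu_n$ converges. The choices $j=K,2K$ give $\mu_{2n}-\mu_n=O(n^{-1/2-c})$, which yields the rate. The bounds on $\mu$ follow from \eqref{mono}.
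\end{proof}

Put $v:=1/\mu$. By Lemma~\ref{l:unif} and Proposition~\ref{p:conc}, simultaneously for $k\le k'\le Cn$,
\begin{equation}\label{incr}
T_{k'}-T_k-\mu(k'-k)\prec\sqrt{k'-k}.
\end{equation}
For $t\le n$, let $M_t:=\max_{u\le t}X_u$. By \eqref{apriori}, $M_t-X_t\prec1$ and $t-T_{M_t}\prec1$. Then \eqref{incr} gives $M_t-vt\prec\sqrt n$. Using \eqref{incr} again, between $M_t$ and $\lfloor vt\rfloor$, we get
\begin{equation}\label{invert}
\sup_{t\le n}\big|X_t-vt+v\,(T_{\lfloor vt\rfloor}-\mu\lfloor vt\rfloor)\big|\prec n^{1/4}.
\end{equation}
In particular, $\sup_{t\le n}|X_t-vt|\prec\sqrt n$. With the Borel--Cantelli lemma, this proves Theorem~\ref{t:speed}(a).

\section{Properties of the speed}\label{s:speed}

We prove Theorem~\ref{t:speed}(b). That $v$ is non-decreasing follows from \eqref{mono}, by coupling the labels monotonically in $\rho$.

\subsection{Proof of differentiability}

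Condition on the arrows and the noise. Let $b_1,\dots,b_Q$ be the labels of the distinct trees queried up to time $T_n$, in order of discovery. The number $Q$ is at most the number of rings before the walk in the all-$0$ environment reaches $n$. The latter does not depend on the labels, is of order $n$, and has an exponential tail. Each outcome has probability $\prod_i\rho^{b_i}(1-\rho)^{1-b_i}$. Differentiating twice, we get
\[
\partial_\rho^2\,\E T_n=\E\big[\bar T_n\,(Z^2+O(Q))\big],\qquad Z:=\sum_{i\le Q}\frac{b_i-\rho}{\rho(1-\rho)} .
\]
Since $Z$ is a stopped martingale with bounded increments, $Z\prec\sqrt n$. Therefore
\begin{equation}\label{second}
\mu_n''\prec n^{1/2}.
\end{equation}
For $n\le n'\le2n$, the function $g:=\mu_{n'}-\mu_n$ satisfies $g=O(n^{-1/2-c})$ and $g''\prec n^{1/2}$ on $I$. Landau's inequality $\|g'\|_\infty\le C(\|g\|_\infty+\|g\|_\infty^{1/2}\|g''\|_\infty^{1/2})$ shows that $g'$ is polynomially small. Hence $\mu$ is continuously differentiable, and so is $v$. Moreover,
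\begin{equation}\label{deriv}
\mu_n'-\mu'=O(n^{-c}).
\end{equation}

\subsection{Proof of $v(0+)=v_0$ and $v(1-)=v_1$}

Fix $i\in\{0,1\}$ and $\eps_0>0$. For a large integer $\ell_0$, let $\ell_{k+1}:=\lfloor\sqrt{\ell_k}\rfloor\ell_k$ and $\eps_{k+1}:=\eps_k+\ell_k^{-1/4}$. We show that, for $\rho$ close to $i$ and all $k$,
\begin{equation}\label{ind}
\P\big(|T_{\ell_k}-\ell_k/v_i|>\eps_k\ell_k\big)\le\ell_k^{-d-3}.
\end{equation}
This gives $|\mu-1/v_i|\le2\eps_0$, as required.

In the constant environment $i$, the probability in \eqref{ind} for $k=0$ is exponentially small in $\ell_0$. The law of $T_{\ell_0}$ is continuous in $\rho\in[0,1]$ in total variation. So \eqref{ind} holds for $k=0$ when $\rho$ is close to $i$. The induction step uses only estimates that are uniform in $\rho\in(0,1)$.

Take $n=\ell=\ell_k$ and $K=\lfloor\sqrt\ell\rfloor$. Call $j<K$ \emph{bad} if
\[
\P\big(|T_\ell^z-\ell/v_i|>\eps_k\ell\ \big|\ \xi\big)>1/\ell
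\]
for some $z=(x,t)$ with $x_1=j\ell$, $|x-j\ell e_1|\le\ell$ and integer $0\le t\le C\ell^{3/2}$. By \eqref{ind}, Markov's inequality and a union bound, $j$ is bad with probability at most $1/\ell$. This event depends on $\xi$ in $B_{2\ell\log^2\ell}+j\ell e_1$. By Corollary~\ref{c:ros}, the number of bad $j$ is $O_\prec(1)$.

W.o.p.\ the walk $W$ first reaches each level $j\ell$ within the above range of sites and times. A walk started at time $\lfloor t\rfloor$ sees no ring before time $t$ with probability at least $c$. So, given $\xi$ and the past, if $j$ is not bad then $T_{(j+1)\ell}-T_{j\ell}$ differs from $\ell/v_i$ by more than $\eps_k\ell+1$ with probability at most $C/\ell$. Altogether only $O_\prec(1)$ of the $K$ crossings deviate by that much, and each takes time $O_\prec(\ell)$. Thus
\[
|T_{K\ell}-K\ell/v_i|\le K(\eps_k\ell+1)+O_\prec(\ell),
\]
which proves \eqref{ind} for $k+1$, provided $\ell_0$ is large.

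\section{Linear response, variance and functional CLT}\label{s:clt}

We prove Theorem~\ref{t:main}(a) in Sections~\ref{s:lr}--\ref{s:nondeg} and Theorem~\ref{t:main}(b) in Section~\ref{s:fclt}. Part (c) follows from part (a) and Theorem~\ref{t:speed}(b), because the critical values of a $C^1$ function on an interval form a null set.

\subsection{Linear response}\label{s:lr}

In this subsection $d=3$. For large $S$, put $u:=S^{3/4}$ and
\[
\varphi(x):=P_{S-u}\,\xi_{-S}(x)-\rho=\E[\xi_{-u}(x)-\rho\mid\xi_{-S}] .
\]
By Lemma~\ref{l:reg}, $\varphi(0)\prec S^{-1/4}$ and $\varphi(x)-\varphi(0)\prec|x|S^{-3/4}$. All scales below lie between two positive powers of $S$, so the meaning of $\prec$ is unambiguous.

\begin{lemma}\label{l:lr}
For every $c_0>0$ there is a $c>0$ such that, for $S^{1/100}\le n\le S^{1/2-c_0}$,
\[
\big\|\E[\bar T_n\mid\xi_{-S}]-\mu'(\rho)\,n\,\varphi(0)\big\|_2=O(nS^{-1/4-c}).
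\]
\end{lemma}

\begin{proof}
First let $n\le S^{1/50}$. Generate the $O_\prec(n)$ lineages as in (V4). The probability that two of the walks meet at a time earlier than $-u$ is $O_\prec(n^2u^{-1/2})$. Up to this error, the distinct lineages at time $-u$ carry, given $\xi_{-S}$, independent opinions with means $\rho+\varphi(x)$, where $x$ is their position. Since $|x|\prec\sqrt u$, these means equal $\rho+\varphi(0)+O_\prec(S^{-3/8})$.

In the stationary model with density $\rho+\varphi(0)$, the same description holds with the same error and with all means equal to this density. Since $T_n\prec n$, we get
\[
\E[T_n\mid\xi_{-S}]=n\,\mu_n(\rho+\varphi(0))+O_\prec(n^3S^{-3/8}).
\]
Taylor's formula, \eqref{second} and \eqref{deriv} give the claim for these $n$.

For larger $n$, take $a=\frac12$ and $\theta=\delta/8$ in \eqref{scales}, and suppose that the claim holds for $m$. Let
\[
f:=\E[\bar T_n\mid\xi_{-s}]-\E[\bar\Sigma_K\mid\xi_{-s}] .
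\]
By Proposition~\ref{p:blocks}(b), $\|f\|_2\le Cn^{1/2-\delta/10}$. Up to a uniformly negligible error, $f$ depends only on $\xi_{-s}$ in $\{|x|\le2n\}$. So Lemma~\ref{l:corr}(b), shifted in time by $s$, and \eqref{mass} give
\[
\big\|\E[f\mid\xi_{-S}]\big\|_2\prec(nS^{-1/2})^{1/2}\,n^{1/2-\delta/10}=n^{1-\delta/10}S^{-1/4}.
\]
By the claim for $m$ and translation invariance,
\[
\Big\|\E[\bar\Sigma_K\mid\xi_{-S}]-\mu'(\rho)\,m\sum_{k<K}\varphi(kLe_1)\Big\|_2=O(nS^{-1/4-c}).
\]
Finally, $\varphi(kLe_1)-\varphi(0)\prec S^{-1/4-c_0}$ and $Km=n(1+O(n^{-c}))$. This proves the claim for $n$, possibly with a smaller $c$. Since $m$ is of order $n^{1-\theta}$, a bounded number of such steps leads down to the first case.
\end{proof}

\subsection{Asymptotics of the variance}

Let $\Lambda_*:=3\rho(1-\rho)\mu'(\rho)^2/(\pi G(0))$ for $d=3$, and $\Lambda_*:=0$ for $d\ge4$.

\begin{proposition}\label{p:var}
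There is a $D_*\in\R$ such that $V(n)=\Lambda_*n\log n+D_*n+O(n^{1-c})$.
\end{proposition}

\begin{proof}
Take $a=\frac12$ and $\theta=\delta/8$ in \eqref{scales}, and let $\gamma_i:=\Cov(\tau_0,\tau_i)$. Then $\gamma_i\prec L$ for all $i$. We claim that
\begin{equation}\label{gamma}
\gamma_i=\frac Li\Big(\frac{\Lambda_*}2+O(n^{-c})\Big),\qquad K^{1/4}\le i\le2K .
\end{equation}
For $d\ge4$, Lemma~\ref{l:corr}(a) and the tube bound in \eqref{mass} give
\[
\gamma_i\prec L^{(d-1)/2}(iL)^{2-d}L\le L^{1/2}/i .
\]
For $d=3$, take $S:=(iL)^2n^{-\eps}$ with $\eps$ small. W.o.p.\ the lineages of the two blocks stay in disjoint half-spaces down to time $-S$. Up to negligible errors, $\tau_0$ and $\tau_i$ are therefore independent given $\xi_{-S}$, and so are $\xi_{-u}(0)$ and $\xi_{-u}(iLe_1)$. By Lemma~\ref{l:lr} and (V1),
\begin{align*}
\gamma_i&=\mu'(\rho)^2m^2\Cov\big(\varphi(0),\varphi(iLe_1)\big)+O(m^2S^{-1/2-c})\\
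&=\mu'(\rho)^2m^2\rho(1-\rho)\,\frac{G(iLe_1)}{G(0)}+O(m^2S^{-1/2-c}).
\end{align*}
Here $c$ does not depend on $\eps$. Taking $\eps$ small enough and using (V1) again, we get \eqref{gamma}.

Let $n\le n'\le2n$ and $j:=\lfloor n'/L\rfloor\in[K,2K]$. By \eqref{approx} and \eqref{incr}, $V(n')=\Var\Sigma_j+O(n^{1-c})$. Consequently,
\[
\frac{V(n')}{n'}-\frac{V(n)}n=\frac2L\sum_{i\ge1}w_i\gamma_i+O(n^{-c}),\qquad w_i:=\Big(1-\frac ij\Big)_+-\Big(1-\frac iK\Big)_+ .
\]
Since $0\le w_i\le i/K$, the terms with $i<K^{1/4}$ contribute $O_\prec(K^{-1/2})$. Also $\sum_iw_i/i=\log(j/K)+O(1/K)$. By \eqref{gamma}, the right-hand side equals $\Lambda_*\log(n'/n)+O(n^{-c})$. So $V(n)/n-\Lambda_*\log n$ converges at a polynomial rate.
\end{proof}

By \eqref{invert}, $\Var X_t=v^2V(\lfloor vt\rfloor)+O(t^{4/5})$. Since $\mu'=-v'/v^2$, this proves \eqref{varX} with
\[
\Lambda=v^3\Lambda_*,\qquad D=v^3(D_*+\Lambda_*\log v).
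\]

\subsection{Non-degeneracy}\label{s:nondeg}

To finish the proof of Theorem~\ref{t:main}(a), it suffices to show the following.

\begin{proposition}
$\limsup_{n\to\infty}V(n)/n>0$.
\end{proposition}

\begin{proof}
Take $I=\{\rho\}$, and let $a\le\frac12$ be the smallest admissible exponent.

\emph{Step 1: $a>0$.} We exhibit a perturbation that moves $T_n$ but cannot be detected; see \cite{Ch} for this general method. Suppose that $a=0$. Each new level requires a jump to the right, so $\E T_{k+1}-\E T_k\ge1/\alpha_1$. With $g(t):=\max\{k\colon\E T_k\le t\}$ and $\eps:=\delta/10$, Lemma~\ref{l:unif} and \eqref{apriori} show that
\[
E:=\big\{|\bar T_n|\le n^\eps,\ \ |X_t-g(t)|\le n^\eps\text{ for all }t\le T_n\big\}
\]
holds w.o.p. Given the noise, $E$ is determined by $\xi$ at the points $((x,Y_t),t)$ such that $t\le Cn$ is a ring and $|x-g(t)|\le n^\eps+1$. W.o.p.\ this set satisfies the hypothesis of Lemma~\ref{l:clock}.

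Now multiply the rates of the noise and of the arrows at positive times by $1+\zeta$, keeping the law of $\xi_0$. The law of the noise on $[0,Cn]$ changes by $O(\zeta\sqrt n)\to0$ in total variation. By Lemma~\ref{l:clock}, the probability of $E$ still tends to $1$. But the new hitting time has the law of $T_n/(1+\zeta)$. It is thus w.o.p.\ below the old mean by at least $cn^{1/20}$, so the probability of $E$ tends to $0$. This is a contradiction.

\emph{Step 2: for every $\eps>0$, $V(n)\ge n^{2a-\eps}$ infinitely often.} Otherwise, take $\theta<\eps/2$ in Proposition~\ref{p:blocks}(a). Then $\bar T_n\prec m^a$, so $a(1-\theta)<a$ is admissible, which is impossible.

\emph{Step 3: doubling.} By association, $\Var\Sigma_{2K}\ge2\Var\Sigma_K$. Write $r(n):=\sqrt{V(n)/n}$ and $c_1:=a\delta/5$. By \eqref{approx},
\[
r(2n)\ge r(n)-Cn^{a-1/2-c_1}.
\]
Since $a\le\frac12$, summation gives $r(2^kn)\ge r(n)-Cn^{a-1/2-c_1}$ for all $k$. By Step 2, the right-hand side is positive for some large $n$.
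\end{proof}

\subsection{Functional CLT}\label{s:fclt}

We use two inequalities of Newman and Wright \cite{NW}. For centered, square-integrable, associated variables $Z_k$ with partial sums $S_j$,
\begin{gather}
\Big|\E e^{i\sum_k\lambda_kZ_k}-\prod_k\E e^{i\lambda_kZ_k}\Big|\le\sum_{k<l}|\lambda_k\lambda_l|\Cov(Z_k,Z_l),\label{nw1}\\
\P\Big(\max_{i\le j}|S_i|\ge x\|S_j\|_2\Big)\le2\,\P\Big(|S_j|\ge(x-\sqrt2)\|S_j\|_2\Big).\label{nw2}
\end{gather}
By \eqref{invert}, Proposition~\ref{p:conc} and the regular variation of $V$, it suffices to prove that
\[
B^n_t:=\bar T_{\lfloor nt\rfloor}/\sqrt{V(n)},\qquad t\in[0,1],
\]
converges to Brownian motion. Take $a=\frac12$ and any $0<\theta\le\delta/8$. We now know that $V(n)\ge cn$ for large $n$. So \eqref{approx} and \eqref{incr} show that $B^n$ is uniformly close in probability to $\bar\Sigma_{\lfloor Kt\rfloor}/\sqrt{V(n)}$.

\paragraph{Finite-dimensional distributions.}
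By Proposition~\ref{p:var}, $KV(m)/V(n)$ tends to $1-\theta$ if $\Lambda_*>0$, and to $1$ otherwise. Since $\Var\Sigma_K/V(n)\to1$, we have
\[
\limsup_{n\to\infty}\frac1{V(n)}\sum_{k<l<K}\Cov(\tau_k,\tau_l)\le\frac\theta2 .
\]
By \eqref{nw1}, replacing the $\tau_k$ by independent copies changes the joint characteristic function of finitely many increments, at a fixed argument, by $O(\theta)+o(1)$. The independent copies satisfy Lyapunov's condition, because $\bar\tau_k\prec\sqrt m$. Their normalized partial sums converge to a Brownian motion with variance $1-\theta$ or $1$. The process $B^n$ does not depend on $\theta$, so letting $\theta\downarrow0$ gives the required convergence.

\paragraph{Tightness.}
Fix $\theta$ and $r\in(0,1)$, and let $j:=\lfloor rK\rfloor$. Then $\Var\Sigma_j/V(n)\to r$. By the previous paragraph, $\bar\Sigma_j/\sqrt{rV(n)}$ converges in law to a standard normal variable $\mathcal N$. By \eqref{nw2}, for every $x>0$,
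\[
\limsup_{n\to\infty}\P\Big(\max_{i\le j}|\bar\Sigma_i|\ge x\sqrt{V(n)}\Big)\le2\,\P\big(|\mathcal N|\ge x/\sqrt r-\sqrt2\big)=o(r)\quad\text{as }r\downarrow0 .
\]
Since $(\tau_k)$ is stationary, this is the standard criterion for tightness with continuous limits. Theorem~\ref{t:main}(b) follows. \qed

\end{document}
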